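\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\GL}{\mathrm{GL}}

\title{Measure rigidity for random dynamics in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random walk by $C^2$ diffeomorphisms of a closed manifold, with a finite logarithmic moment, and an ergodic stationary measure with a positive Lyapunov exponent. We prove that either some invariant subbundle fails to contain the unstable distribution, or the measure is finitely supported, or it is SRB. When the top exponent is not simple, invariant fields of probability measures on Grassmannians count as subbundles. If there is no proper invariant subbundle, the measure is finitely supported or absolutely continuous. Zero exponents are allowed and no volume need be preserved. This extends the trichotomy of Brown and Rodriguez Hertz from surfaces to all dimensions. We also prove a stiffness theorem for $C^1$ diffeomorphisms.
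\end{abstract}
\maketitle

\section{Introduction}

A single hyperbolic automorphism of a torus has a great many invariant measures. A random walk on a sufficiently large group of automorphisms has very few stationary measures: by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and Benoist and Quint \cite{BQ}, the ergodic ones are finitely supported or Haar. The exponential drift argument of \cite{BQ} was developed further by Eskin and Mirzakhani \cite{EM} for the action of $\mathrm{SL}(2,\R)$ on moduli space.

Brown and Rodriguez Hertz \cite[Theorem 3.1]{BRH} carried these ideas over to nonlinear dynamics. For random $C^2$ diffeomorphisms of a closed surface, they proved that an ergodic hyperbolic stationary measure is finitely supported or SRB, unless its stable distribution is non-random. Brown, Lee, Obata and Ruan \cite{BLOR} promoted the SRB property to absolute continuity for surface walks that are nearly conservative and satisfy uniform expansion conditions.

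In higher dimension the closest work is that of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH}, on finitely supported walks by $C^\infty$ diffeomorphisms. They obtain extra invariance under a quantitative non-integrability condition. From this they deduce that a stationary measure is invariant if no invariant subbundle has a negative sum of exponents. For conservative walks that are uniformly expanding in all dimensions, they show that an ergodic measure without zero exponents is finitely supported or absolutely continuous. Zero exponents are allowed in two recent papers, both of which assume uniform gaps in the Lyapunov spectrum. B\'enard and Zhang \cite{BZ} prove rigidity and equidistribution near the conservative regime. In \cite{BEFRH2}, absolute continuity is proved for invariant measures already known to be absolutely continuous along suitable stable manifolds.

In this article we prove the trichotomy of \cite{BRH} in every dimension, under the same moment condition (Theorem \ref{thm:main}). The measure need not be hyperbolic, the walk may be far from conservative, and no uniform expansion or gap is assumed. When the derivative cocycle is irreducible, we show that the measure is finitely supported or absolutely continuous (Theorem \ref{thm:ac}). This sharpens the trichotomy on surfaces too. We also extend the invariance theorem of \cite{BEFRH}, on closed manifolds, to $C^1$ diffeomorphisms (Theorem \ref{thm:stiff}). We do not treat the general skew products of \cite{BRH}, the noncompact spaces of \cite{BEFRH}, or equidistribution.

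The proof does not use exponential drift. We magnify the stationary measure around a typical point and show that the limiting measure is a product along the Oseledets splitting. The limit does not depend on the random word, whereas the splitting does. A measure that is a product in two different ways has translation symmetries, and these yield entropy.

Several ingredients are borrowed. Tangent distributions, their Palm property, and their behavior under smooth maps come from Hochman \cite{H1,H2}, following Furstenberg and M\"orters--Preiss. The product structure is modeled on the product lemma of Einsiedler and Katok \cite{EK}, with magnification as the second commuting action. At the level of dimension, product structure for hyperbolic measures is proved in \cite{BPS,BL}. Removing correlations by Gaussian observations is an idea from stochastic localization \cite{El}. Changing the future while keeping the past is basic to \cite{BQ,EM,BRH}. Our entropy estimates combine Ma\~n\'e's partitions \cite{Ma} with local entropy averages as in \cite{HS}. Absolute continuity rests on theorems of Alberti--Marchese \cite{AM} and De Philippis--Rindler \cite{DR}. A related link between a dimension deficit and non-random directions was found for planar self-affine measures in \cite{HR}.

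\section{Preliminary definitions and constructions}

Let $M$ be a closed, connected, $C^\infty$ Riemannian manifold of dimension $d$, scaled to have diameter at most $1$. Let $\nu$ be a Borel probability measure on $\Diff^1(M)$. For $1\le s\le 2$, we say that $(\ast_s)$ holds if $\nu$-a.e.\ $f$ is $C^s$ and
\begin{equation}\tag{$\ast_s$}
\int \log^+|f|_{C^s}+\log^+|f^{-1}|_{C^s}\,d\nu(f)<\infty .
\end{equation}
We always assume $(\ast_1)$. Write $\Lip(f)$ for the larger of the Lipschitz constants of $f$ and $f^{-1}$. Throughout, $\mu$ is an ergodic $\nu$-stationary probability measure on $M$. It is \emph{invariant} if $f_*\mu=\mu$ for $\nu$-a.e.\ $f$. If $\mu$ has an atom, the atoms of maximal mass form a finite invariant set, so $\mu$ is finitely supported and invariant.

A word $\omega=(f_n)_{n\in\mathbb Z}$ has a \emph{past} $\omega^-=(f_n)_{n<0}$ and a \emph{future} $\omega^+=(f_n)_{n\geq0}$. Let $\sigma$ be the shift and put $f^n_\omega=f_{n-1}\circ\dots\circ f_0$. On the space $X$ of pairs $p=(\omega,x)$ define $F(\omega,x)=(\sigma\omega,f_0x)$. There is a unique $F$-invariant probability measure $m$ under which $(\omega^+,x)$ has law $\nu^\N\times\mu$. It is ergodic, and under $m$ the future $\omega^+$ is independent of $(\omega^-,x)$; see \cite[Chapter I]{LQ} or \cite[Section 4]{BRH}.

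Let $A(p)=D_xf_0$, and let $A^n(p)$, $n\in\mathbb Z$, be the associated cocycle. Denote its exponents by $\lambda_1>\dots>\lambda_r$, their multiplicities by $d_i$, and the Oseledets splitting by $T_xM=\bigoplus_iE^i(p)$. Put
\[
E^{\le i}=\bigoplus_{j\le i}E^j,\qquad E^{>i}=\bigoplus_{j>i}E^j,\qquad E^u=\bigoplus_{\lambda_j>0}E^j .
\]
The components of a vector $v$ are written $v^i$, $v^{\le i}$, $v^{>i}$. The space $E^{\le i}$ depends only on $(\omega^-,x)$, and $E^{>i}$ only on $(\omega^+,x)$. A field of subspaces is \emph{non-random} if it agrees a.e.\ with a function of $x$.

Let $h$ be the entropy of the random system, that is, the entropy of $(F,m)$ relative to the factor $\omega$. The Margulis--Ruelle inequality \cite{BB} states that $h\le\sum_{\lambda_i>0}d_i\lambda_i$. The measure $\mu$ is \emph{SRB} if the conditional measures of $m$ on fiber-wise unstable manifolds are absolutely continuous. Under $(\ast_2)$, by \cite[Theorem VI.1.1]{LQ}, this is equivalent to
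\begin{equation}\label{eq:pesin}
h=\sum_{\lambda_i>0}d_i\lambda_i .
\end{equation}

\begin{definition}
Let $1\le k\le d$. An \emph{invariant subbundle} of rank $k$ is a measurable field of $k$-planes $L(x)\subset T_xM$ with $D_xf\,L(x)=L(fx)$ for $(\nu\times\mu)$-a.e.\ $(f,x)$.

An \emph{invariant generalized subbundle} of rank $k$ is a measurable field $\theta$ of probability measures $\theta_x$ on the Grassmannians of $k$-planes in $T_xM$, with $(D_xf)_*\theta_x=\theta_{fx}$ for $(\nu\times\mu)$-a.e.\ $(f,x)$. It is \emph{proper} if $k<d$. It \emph{contains $E^u$} if $E^u(\omega,x)\subset L$ for $m$-a.e.\ $(\omega,x)$ and $\theta_x$-a.e.\ $L$.
\end{definition}

Subbundles correspond to Dirac measures $\theta_x$. Other examples come from finite unions of subbundles permuted by the dynamics, and from invariant conformal structures. Note that $\theta$ must be preserved by almost every $f$, which is much stronger than stationarity.

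\section{Statement of results}

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of any dimension and let $\nu$ satisfy $(\ast_s)$ for some $s>1$. Let $\mu$ be an ergodic $\nu$-stationary measure with $\lambda_1>0$. Then either
\begin{enumerate}
\item some invariant generalized subbundle does not contain $E^u$,
\item $\mu$ is finitely supported, and hence invariant, or
\item the entropy formula \eqref{eq:pesin} holds; in particular, $\mu$ is SRB if $s=2$.
\end{enumerate}
If $\lambda_1$ is simple, the word ``generalized'' may be omitted from \textup{(1)}.
\end{theorem}

Under a spanning condition, the last alternative improves to absolute continuity with respect to the Riemannian volume.

\begin{theorem}\label{thm:ac}
Assume $(\ast_2)$ and $\lambda_1>0$.
\begin{enumerate}
\item[(a)] If $\mu$ is SRB and no proper invariant subbundle contains $E^u$, then $\mu$ is absolutely continuous.
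\item[(b)] Suppose that there is no proper invariant generalized subbundle, or that $\lambda_1$ is simple and there is no proper invariant subbundle. Then $\mu$ is finitely supported or absolutely continuous.
\end{enumerate}
\end{theorem}

The theorem of Brown and Rodriguez Hertz is standard when all exponents have the same sign, as they point out. Its remaining case is contained in the following corollary.

\begin{corollary}\label{cor:surface}
Let $M$ be a surface. Assume $(\ast_2)$ and $\lambda_2\le0<\lambda_1$. Then either
\begin{enumerate}
\item the line field $E^2$ is non-random,
\item $\mu$ is finitely supported,
\item $\mu$ is SRB and $E^u$ is non-random, or
\item $\mu$ is SRB and absolutely continuous.
\end{enumerate}
\end{corollary}

Our last theorem needs only one derivative. For finitely supported measures on $\Diff^\infty(M)$ it is due to \cite{BEFRH}.

\begin{theorem}\label{thm:stiff}
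Assume $(\ast_1)$. If there is no invariant subbundle on which the sum of the Lyapunov exponents is negative, then $\mu$ is invariant.
\end{theorem}

\section{Some applications}

In this section $d\ge2$, condition $(\ast_2)$ holds, and $\nu$-a.e.\ $f$ preserves a fixed smooth volume. Thus $\sum d_i\lambda_i=0$.

\begin{corollary}\label{cor:vol}
If there is no proper invariant generalized subbundle, then $\mu$ is finitely supported or is the normalized restriction of volume to an invariant set.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:sub}(c) below the exponents are not all equal, so $\lambda_1>0$. By Theorems \ref{thm:stiff} and \ref{thm:ac}, $\mu$ is invariant, and is finitely supported or absolutely continuous. In the second case its density is an invariant function, hence is constant $\mu$-a.e.
\end{proof}

Following \cite{BEFRH}, call $\nu$ \emph{uniformly expanding in dimension $k$} if, for some $N$, the integral $\int\log|\det(D_xf^N_\omega|_L)|\,d\nu^\N$ has a positive lower bound over all $x$ and all $k$-planes $L\subset T_xM$. For symmetric walks on closed manifolds, the next result removes the hyperbolicity hypothesis from the classification in \cite{BEFRH}. As observed in \cite{BZ}, that hypothesis always fails for symmetric walks in odd dimension.

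\begin{corollary}
Suppose that $\nu$ and its image under $f\mapsto f^{-1}$ are uniformly expanding in each dimension $1\le k<d$. Then every ergodic stationary measure satisfies the conclusion of Corollary \ref{cor:vol}.
\end{corollary}

\begin{proof}
The sum of the exponents on a proper invariant subbundle is positive, so $\mu$ is invariant by Theorem \ref{thm:stiff}. If $\theta$ were a proper invariant generalized subbundle, then $\int\theta_x\,d\mu$ would be invariant under $Df$ for $\nu$-a.e.\ $f$. With respect to this measure and $\nu$, the means of $\log|\det(Df|_L)|$ and $\log|\det(Df^{-1}|_L)|$ are opposite. By hypothesis both are positive, a contradiction.
\end{proof}

\section{Background and notation}

Balls are closed, and $B(R)$ is the ball of radius $R$ about $0$ in a Euclidean space. The letter $C$ denotes constants depending only on $M$, unless stated otherwise. We identify each $T_xM$ with $\R^d$ by a Borel orthonormal frame that is continuous on an open set of full $\mu$-measure. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information.

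\subsection{Generalized subbundles}\label{sec:gen}
Let $\kappa_x$ be a measurable family of probability measures on an auxiliary space, and give $(p,y)$ the law $m(dp)\kappa_x(dy)$. We use two observations repeatedly.

First, $\omega^+$ is independent of $(\omega^-,x,y)$. So a function of $(\omega^-,x,y)$ that agrees a.e.\ with a function of $(\omega^+,x,y)$ depends only on $(x,y)$.

Second, suppose that $\GL(d,\R)$ acts on the auxiliary space and $(D_xf)_*\kappa_x=\kappa_{fx}$ a.e. By ergodicity, the $\kappa_x$-probability of an invariant set of pairs $(x,y)$ does not depend on $x$. Let $U(x,y)\subset T_xM$ be an equivariant subspace. Condition on an invariant set of positive probability on which $\dim U$ is a nonzero constant. Then the law of $U$ given $x$ is an invariant generalized subbundle.

Let $V^u(x)$ be the smallest subspace containing $E^u(\omega,x)$ for almost every $\omega$, conditionally on $x$.

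\begin{lemma}\label{lem:sub}
\begin{enumerate}
\item[(a)] Let $\theta$ be an invariant generalized subbundle. For a.e.\ $(p,L)$ we have $L=\bigoplus_i(L\cap E^i)$, and the numbers $\dim(L\cap E^i)$ depend only on $(x,L)$.
\item[(b)] Let $\lambda_1>0$. Then $V^u$ is an invariant subbundle. If $d_1=1$ and some invariant generalized subbundle does not contain $E^u$, then some invariant subbundle does not contain $E^u$.
\item[(c)] If an invariant subbundle carries only one exponent, there is an invariant generalized subbundle of rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Oseledets' theorem to $A|_L$ over the invertible measure-preserving map $(p,L)\mapsto(Fp,A(p)L)$. Each resulting subspace of $L$ has a two-sided exponent, so it lies in some $E^i$. Hence $\dim(L\cap E^{\le i})=\dim L-\dim(L\cap E^{>i})$, and the first observation applies.

(b) Almost surely $E^u(p)\subset A(p)^{-1}V^u(f_0x)$. Since $f_0$ is independent of $(\omega^-,x)$, this gives $A(p)V^u(x)\subset V^u(f_0x)$. The two dimensions have the same law, so equality holds. The same argument applies to the smallest subspace $V'(x)$ containing almost every $E^1(\omega,x)$.

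Let $V''(x)$ be the largest subspace contained in almost every $E^{>1}(\omega,x)$. Since $\sigma\omega^+$ is independent of $(f_0,x)$, we have $A(p)V''(x)\subset V''(f_0x)$, and again equality holds.

Now let $d_1=1$ and suppose that $\theta$ does not contain $E^u$. If $V''\neq0$, it is the required subbundle. Otherwise (a) shows that $\theta_x$-a.e.\ $L$ contains $V'(x)$, so $V'$ is the required subbundle.

(c) We use Ledrappier's invariance principle \cite[Theorem 1]{Le}; see also \cite{AV}. It concerns a log-integrable linear cocycle with a single exponent over an invertible system, and a generating $\sigma$-algebra for which the base map and the cocycle are measurable. It states that the conditional measures of any invariant lift of the base measure to the projective bundle are measurable for that $\sigma$-algebra.

An invariant lift of $m$ to the projectivized subbundle exists, because the fibers are compact. Apply the principle to $F$ with the $\sigma$-algebra of $(\omega^+,x)$, and to $F^{-1}$ with that of $(\omega^-,x)$. The conditional measures then depend only on $x$.
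\end{proof}

\subsection{A covering estimate}
Embed $M$ in a Euclidean space and intersect it with dyadic cubes. This gives finite partitions $\D_t$, $t\geq0$, that refine as $t$ increases. Their atoms have diameter at most $e^{-t}$, and for $R\ge1$ a ball of radius $Re^{-t}$ meets at most $CR^d$ atoms. For any probability measures $\rho,\rho'$ on $M$,
\begin{equation}\label{eq:cover}
\int\frac{\rho'(B(x,Re^{-t}))}{\rho(B(x,e^{-t}))}\,d\rho(x)\le\int\frac{\rho'(B(x,Re^{-t}))}{\rho(\D_t(x))}\,d\rho(x)\le CR^d .
\end{equation}
Indeed, if $\rho'=\delta_y$, each atom meeting $B(y,Re^{-t})$ contributes at most $1$. The general case follows by integration.

The \emph{Furstenberg entropy} is the mean relative entropy $h_F=\int D(f_*\mu\|\mu)\,d\nu(f)$. It is nonnegative, and vanishes exactly when $\mu$ is invariant. The following fact is known; compare \cite{Cr}.

\begin{lemma}\label{lem:qi}
We have $h_F<\infty$. In particular, $f_*\mu=J_f\,\mu$ with $J_f\in L^1(\mu)$ for $\nu$-a.e.\ $f$.
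\end{lemma}

\begin{proof}
By stationarity, the mean relative entropy computed on $\D_t$ equals
\[
\int H_\mu(\D_t)-H_\mu(f^{-1}\D_t)\,d\nu\le\int H_\mu(\D_t\mid f^{-1}\D_t)\,d\nu\le\int\log(C\,\Lip(f)^d)\,d\nu .
\]
Let $t\to\infty$ and use monotone convergence.
\end{proof}

\subsection{Tangent distributions}
Fix a continuous function $\chi$ on $[0,\infty)$, non-increasing, with $1_{[0,1]}\le\chi\le1_{[0,2]}$. For a vector $v$ write $\chi(v)=\chi(\|v\|)$. Let $\M$ be the space of Radon measures on $\R^d$ whose support contains $0$, taken modulo positive scalars. With the normalization $\eta(\chi)=1$ and the vague topology, $\M$ is Polish. The group $\GL(d,\R)$ acts continuously on $\M$ by push-forward. Write $\sS_t$ for the action of $v\mapsto e^tv$. For $v\in\operatorname{supp}\eta$, let $\eta^v\in\M$ be the translate of $\eta$ by $-v$.

Fix a small $r_0$ below the injectivity radius. For $x\in\operatorname{supp}\mu$, let $\mu_{x,t}\in\M$ be the image of $\mu|_{B(x,r_0)}$ under $y\mapsto e^t\exp_x^{-1}y$. By \eqref{eq:cover},
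\begin{equation}\label{eq:double}
\int\frac{\mu_{x,t}(B(R))}{\mu_{x,t}(B(R'))}\,d\mu(x)\le C(R/R')^d\qquad(0<R'\le R).
\end{equation}
Hence the laws of $\mu_{x,t}$ are tight in $\M$, uniformly in $t$.

\begin{definition}
A \emph{tangent distribution} is a limit $Q=\mu(dx)Q_x(d\eta)$, along some sequence $T_j\to\infty$, of the laws of $(x,\mu_{x,t})$, where $x$ has law $\mu$ and $t$ is independent and uniform in $[0,T_j]$. We associate to $Q$ the measure $P=m(dp)Q_x(d\eta)$ on $X\times\M$.
\end{definition}

Every sequence $T_j\to\infty$ has a subsequence defining a tangent distribution. Since the marginal on $X$ is fixed,
\begin{equation}\label{eq:conv}
\frac1{T_j}\int_0^{T_j}\!\!\int\phi(p,\mu_{x,t})\,dm\,dt\longrightarrow\int\phi\,dP
\end{equation}
for every bounded $\phi$ that is measurable in $p$ and continuous in $\eta$. The bound \eqref{eq:double} passes to $Q$, with a larger $C$. By the Borel--Cantelli lemma, $\eta(B(R))=O(R^{d+1})$ as $R\to\infty$, almost surely.

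\section{Main propositions and proof of Theorem \ref{thm:main}}

\subsection{Main propositions}
Let $Q$ be any tangent distribution. The first three propositions use only $(\ast_1)$.

\begin{proposition}\label{prop:Q}
\begin{enumerate}
\item[(a)] Almost every $Q_x$ is $\sS_t$-invariant, and $(D_xf)_*Q_x=Q_{fx}$ for $(\nu\times\mu)$-a.e.\ $(f,x)$. Thus $P$ is preserved by $\sS_t$ and by $\tilde F(p,\eta)=(Fp,A(p)\eta)$.
\item[(b)] If a property holds for $P$-a.e.\ $(p,\eta)$, then for $P$-a.e.\ $(p,\eta)$ and $\eta$-a.e.\ $v$ it holds at $(p,\eta^v)$.
\end{enumerate}
\end{proposition}

For $\eta\in\M$, let $V=V(\eta)$ be the largest linear subspace whose translations preserve $\eta$. Let $W=W(\eta)$ be the linear span of the support of $\eta$. These are equivariant Borel functions of $\eta$, and $V\subset W$. The next proposition is the core of the paper.

\begin{proposition}\label{prop:main}
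\begin{enumerate}
\item[(a)] For $P$-a.e.\ $(p,\eta)$, we have $\eta=\eta^1\times\dots\times\eta^r$, where $\eta^i$ is a Radon measure on $E^i(p)$.
\item[(b)] The spaces $V$ and $W$ are the sums of their intersections with the $E^i$. Each space $U_i=V+(W\cap E^i)$ agrees $P$-a.e.\ with a function of $(x,\eta)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:deg}
Suppose that $\mu$ has no atoms.
\begin{enumerate}
\item[(a)] If $Q(\eta=\delta_0)>0$, there is an invariant generalized subbundle of rank one.
\item[(b)] If $W\subset E^u$ holds $P$-a.s., there is an invariant generalized subbundle of rank one that is not almost surely contained in $E^u$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:ent}
Assume $(\ast_s)$ with $s>1$, and $\lambda_1>0$. Then \eqref{eq:pesin} holds in each of the following cases:
\begin{enumerate}
\item[(a)] $P(E^u\subset V)=1$ for every tangent distribution;
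\item[(b)] $E^u$ is a non-random line field, and $P(E^u\subset V)>0$ for some tangent distribution.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that (1) and (2) fail. Then $\mu$ has no atoms, and every invariant generalized subbundle contains $E^u$. By Section \ref{sec:gen} and Proposition \ref{prop:Q}, for any tangent distribution, almost surely $V=0$ or $V\supset E^u$. If $Q(V=0)=0$ for every $Q$, Proposition \ref{prop:ent}(a) gives (3). So fix $Q$ with $Q(V=0)>0$.

Suppose that the invariant set $\{V=0,\ U_i\ne0\}$ has positive probability. On this set $U_i\subset E^i$. By Proposition \ref{prop:main}(b) and Section \ref{sec:gen}, also $U_i\supset E^u$ there. Hence $i=1$ and $U_1=E^1=E^u$ on this set. We draw two conclusions.

First, $W\subset E^u$ almost surely on $\{V=0\}$.

Second, there is an invariant generalized subbundle of rank one. If $Q(\eta=\delta_0)>0$, this is Proposition \ref{prop:deg}(a). Otherwise $E^u=E^1=U_1(x,\eta)$ on an invariant set of pairs $(x,\eta)$ of positive probability. Since $\eta$ and $\omega$ are independent given $x$, the field $E^u$ is then non-random. It is thus an invariant subbundle with one exponent, and Lemma \ref{lem:sub}(c) applies.

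This generalized subbundle of rank one contains $E^u$. Therefore $E^u$ is a non-random line field. If $V=0$ almost surely, the first conclusion and Proposition \ref{prop:deg}(b) would give alternative (1). So $P(E^u\subset V)>0$, and Proposition \ref{prop:ent}(b) gives (3).

The last assertion of the theorem is Lemma \ref{lem:sub}(b). \qed

\section{Proof of Proposition \ref{prop:Q}}\label{sec:Q}

\subsection{Equivariance}
Invariance under $\sS_t$ follows from $\sS_t\mu_{x,t'}=\mu_{x,t+t'}$ and the averaging over scales.

Fix $f$ with $f_*\mu=J_f\mu$. By the Besicovitch differentiation theorem, for $\mu$-a.e.\ $x$ the point $fx$ is a Lebesgue point of $J_f$ with respect to $\mu$, and $J_f(fx)>0$. Fix such an $x$, and suppose that $\mu_{x,t}\to\eta$ along some sequence $t\to\infty$. The maps
\[
g_t(v)=e^t\exp_{fx}^{-1}f(\exp_xe^{-t}v)
\]
and their inverses converge locally uniformly to $D_xf$ and its inverse. Hence $(f_*\mu)_{fx,t}\to D_xf\,\eta$. On $B(fx,Re^{-t})$, the measures $f_*\mu$ and $J_f(fx)\mu$ differ in total variation by $o(1)$ times their mass. So $\mu_{fx,t}\to D_xf\,\eta$ as well.

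By tightness, $\phi(\mu_{fx,t})-\phi(D_xf\,\mu_{x,t})\to0$ in $L^1(\mu)$ for every bounded continuous $\phi$ on $\M$. Multiply by $g(fx)$, where $g$ is bounded and measurable, and average. By \eqref{eq:conv}, which extends to integrable weights by truncation,
\[
\int g(fx)\,Q_x(\phi\circ D_xf)\,d\mu(x)=\int g(y)J_f(y)\,Q_y(\phi)\,d\mu(y)=\int g(fx)\,Q_{fx}(\phi)\,d\mu(x).
\]
This proves (a).

\subsection{Change of origin}
Fix $R\ge1$. Choose $x$ with law $\mu$. Then choose $y$ with law proportional to $\chi(e^td(x,y)/R)\,\mu(dy)$, and put $v=e^t\exp_x^{-1}y$. For large $t$, \eqref{eq:cover} with $\rho'=\delta_y$ shows that the law of $y$ is at most $C\mu$.

Take $t$ uniform in $[0,T_j]$. Then $(x,\mu_{x,t},v)$ converges in law to $(x,\eta,v)$, where $(x,\eta)$ has law $Q$ and $v$ has law proportional to $\chi(v/R)\eta(dv)$. In the limit, almost surely $v\in\operatorname{supp}\eta$ and the frame is continuous at $x$. The rescaled change of exponential charts from $x$ to $y$ then tends to translation by $-v$. So $(y,\mu_{y,t})$ converges in law to $(x,\eta^v)$.

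It follows that the law of $(x,\eta^v)$ is at most $CQ$. Disintegrating over $x$, we see that the law of $(p,\eta^v)$ is at most $CP$. Letting $R$ run through the integers proves (b). \qed

\section{Proof of Proposition \ref{prop:main}}

\subsection{Product structure}
We argue by induction on $i<r$. Suppose that for $P$-a.e.\ $z=(p,\eta)$ we have $\eta=\eta^1\times\dots\times\eta^{i-1}\times\zeta(z)$, where $\zeta(z)$ is a measure on $E^i\oplus E^{>i}$. For $i=1$ this is vacuous. Let $\mathcal N$ be the set of $z$ for which $\zeta(z)$ is not a product along $E^i\oplus E^{>i}$. Membership in $\mathcal N$ is unaffected by $\tilde F$, by $\sS_t$, and by translation of $\eta$. Suppose for contradiction that $P(\mathcal N)=3\kappa>0$.

The idea is as follows. After rescaling, the backward dynamics is subexponential on $E^i$ and expands $E^{>i}$. Over $N$ steps it therefore reveals little information about the $E^i$-coordinate of a random point. On $\mathcal N$, however, each new scale of the other coordinate would reveal a definite amount.

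Identify $E^i$ and $E^{>i}$ with fixed Euclidean spaces by measurable orthonormal frames. For a probability measure $\pi$ on their product, set
\[
\Delta(\pi)=\min\{1,\ I(a+Z;\,b+Z')\},
\]
where $(a,b)$ has law $\pi$ and $Z,Z'$ are independent standard Gaussian vectors. The function $\Delta$ is translation invariant and lower semicontinuous. Characteristic functions show that it vanishes only on product measures.

A \emph{weight} is a function $g(a,b)=e^{-q_1(a)-q_2(b)}$, taken up to a constant factor, where $q_1,q_2$ are quadratic polynomials with positive definite quadratic parts. Weights are topologized by their coefficients. Since $\zeta(z)$ has polynomial growth, $g\,\zeta(z)$ can be normalized to a probability measure $[g\,\zeta(z)]$, which depends continuously on $g$. Hence, for any compact set $\mathcal G$ of weights,
\begin{equation}\label{eq:pos}
c_{\mathcal G}(z):=\min_{g\in\mathcal G}\Delta([g\,\zeta(z)])>0\qquad\text{for a.e. }z\in\mathcal N .
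\end{equation}

Choose $z$ with law $P$. Then choose $v$ with law proportional to
\[
\exp\big(-\tfrac12(\|v^{\le i-1}\|^2+\|v^i\|^2+\|v^{>i}\|^2)\big)\,\eta(dv),
\]
and put $(a,b)=(v^i,v^{>i})$. Given $z$, the law of $(a,b)$ is $\zeta(z)$ weighted by the standard Gaussian. By Proposition \ref{prop:Q}(b), the law $P'$ of $(p,\eta^v)$ is absolutely continuous with respect to $P$.

Fix $\eps>0$ and a large integer $N$. For $0\le n\le N$ put
\[
\sB_n=e^{\eps N+n\lambda_i}A^{-n}(p)|_{E^i},\quad \sC_n=e^{\eps N+n\lambda_i}A^{-n}(p)|_{E^{>i}},\quad z_n=\sS_{\eps N+n\lambda_i}\tilde F^{-n}(p,\eta^v).
\]
For almost every $p$, as $N\to\infty$,
\begin{equation}\label{eq:B}
\max_{n\le N}\|\sB_n\|=e^{\eps N+o(N)},\qquad\max_{n\le N}\|\sB_n^{-1}\|=e^{-\eps N+o(N)} .
\end{equation}
Using independent standard Gaussian vectors, form the observations
\[
O_n=\sB_na+Z_n,\qquad O_n'=\sB_na+Z_n',\qquad Y_n=\sC_nb+Z''_n .
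\]
For $1\le n\le N$, let $\pi_n$ be the conditional law of $(\sB_na,\sC_nb)$ given $z$, $O_n$ and $Y_{<n}=(Y_0,\dots,Y_{n-1})$.

\begin{claim}\label{cl:upper}
$\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\Ex\,\Delta(\pi_n)\le d\eps$.
\end{claim}

\begin{proof}
Condition on $z$. Let $\mathbf O$ be the collection of all $O_n$ and $O_n'$. Then
\[
\Ex[\Delta(\pi_n)\mid z]\le I(O_n';Y_n\mid O_n,Y_{<n})\le I(\mathbf O;Y_n\mid Y_{<n}).
\]
By the chain rule, the sum over $n$ is at most $I(\mathbf O;Y_0,\dots,Y_N)$. Given $a$, the collection $\mathbf O$ is independent of the $Y_n$, so this is at most $I(\mathbf O;a)$. Now $\mathbf O$ is a linear image of $a$, of rank at most $d$, plus standard Gaussian noise. Since Gaussians maximize entropy for a given covariance,
\[
I(\mathbf O;a)\le\frac d2\log\Big(1+2(N+1)\max_n\|\sB_n\|^2\,\Ex[\|a\|^2\mid z]\Big)\le d\eps N+o(N).
\]
As $\Delta\le1$, we may integrate over $z$ by Fatou's lemma.
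\end{proof}

\begin{claim}\label{cl:lower}
There is $c_0>0$, independent of $\eps$, such that $\Ex\,\Delta(\pi_n)\ge\kappa c_0$ for all large $N$ and all $1\le n\le N$.
\end{claim}

\begin{proof}
By Bayes' formula, the translate of $\pi_n$ by $-(\sB_na,\sC_nb)$ is $[g_n\zeta(z_n)]$, where
\[
-2\log g_n(u,w)=\|a+\sB_n^{-1}u\|^2+\|u-Z_n\|^2+\|b+\sC_n^{-1}w\|^2+\sum_{j<n}\|\sC_j\sC_n^{-1}w-Z_j''\|^2 .
\]
We check that these weights are tight. By \eqref{eq:B}, all $\|\sB_n^{-1}\|$ are at most $1$, with probability tending to one. Next,
\[
\sC_j\sC_n^{-1}=e^{-(n-j)\lambda_i}A^{n-j}(F^{-n}p)|_{E^{>i}} .
\]
So $\|\sC_n^{-1}\|^2$ and $\sum_{j<n}\|\sC_j\sC_n^{-1}\|^2$ are at most $\Gamma(F^{-n}p)$, where
\[
\Gamma(p)=\sum_{k\ge1}e^{-2k\lambda_i}\big\|A^k(p)|_{E^{>i}}\big\|^2<\infty\quad\text{a.e.}
\]
The quadratic part in $u$ is at least $\|u\|^2$. The term $j=n-1$ bounds the quadratic part in $w$ from below by a positive function of $F^{-n}p$ times $\|w\|^2$. Given $p$, the vector $\sum_{j<n}(\sC_j\sC_n^{-1})^{T}Z''_j$ has second moment at most $d\,\Gamma(F^{-n}p)$. Finally, the laws of $a$, $b$, $Z_n$ and $F^{-n}p$ do not depend on $\eps$, $N$ or $n$.

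There is therefore a compact set $\mathcal G$ of weights, independent of $\eps$, such that for large $N$ each $g_n$ lies in $\mathcal G$ with probability at least $1-\kappa$.

The law of $z_n$ is the image of $P'\ll P$ under a $P$-preserving map. By \eqref{eq:pos}, we can thus choose $c_0>0$, independent of $\eps$, $N$ and $n$, such that the event $\{z_n\in\mathcal N,\ c_{\mathcal G}(z_n)<c_0\}$ has probability at most $\kappa$. Since $z_n\in\mathcal N$ with probability $3\kappa$, we have $\Delta(\pi_n)\ge c_0$ with probability at least $\kappa$.
\end{proof}

For $\eps<\kappa c_0/d$ the two claims contradict each other. This proves part (a).

\subsection{Translations}
\begin{lemma}\label{lem:stab}
For $Q$-a.e.\ $(x,\eta)$, every $v$ whose translation maps $\eta$ to a multiple of itself lies in $V(\eta)$.
\end{lemma}

\begin{proof}
Such vectors form a closed subgroup $G(\eta)$ of $\R^d$. Polynomial growth forces each multiple to be $1$, so the identity component of $G(\eta)$ is $V(\eta)$. The distance from $0$ to $G(\eta)\smallsetminus V(\eta)$ lies in $(0,\infty]$, and $\sS_t$ multiplies it by $e^t$. As $Q$ is $\sS_t$-invariant, this distance is almost surely infinite.
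\end{proof}

A translation preserving a product measure preserves each factor up to a scalar. So $V=\bigoplus(V\cap E^i)$ by the lemma. The support of $\eta$ is the product of the supports of the $\eta^i$, each of which contains $0$. So $W=\bigoplus(W\cap E^i)$, and $W\cap E^i$ is spanned by $\operatorname{supp}\eta^i$.

\begin{lemma}\label{lem:two}
Let $\eta\in\M$ satisfy the conclusion of Lemma \ref{lem:stab}. If $\eta$ is a product along both $\R^d=E\oplus E'$ and $\R^d=E\oplus E''$, then $V+(W\cap E')=V+(W\cap E'')$.
\end{lemma}

\begin{proof}
Write $\eta=\rho\times\zeta$ along $E\oplus E'$, and let $\rho'$ be the factor on $E$ in the second decomposition. The space $E''$ is the graph of a linear map $\Phi\colon E'\to E$. Disintegrate $\eta$ over $\R^d/E\cong E'$ using each decomposition. By uniqueness of disintegration, for $\zeta$-a.e.\ $b$ the translate of $\rho'$ by $\Phi b$ is proportional to $\rho$.

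Hence $\Phi(b-b')\in V$ for $(\zeta\times\zeta)$-a.e.\ $(b,b')$. By continuity this holds for all $b,b'\in\operatorname{supp}\zeta$. Taking $b'=0$ gives $\Phi(W\cap E')\subset V$. For $b\in W\cap E'$ we then have $b+\Phi b\in W\cap E''$. This proves one inclusion, and the other is symmetric.
\end{proof}

Given $(x,\eta)$, the past and the future are independent. Keep the past and choose two independent futures. By part (a), Lemma \ref{lem:two} applies with $E=E^{\le i}$ and the two values of $E^{>i}$. So $V+(W\cap E^{>i})$ depends only on $(x,\eta)$.

Now keep the future and choose two pasts independently from their conditional law given $x$. In the same way, $V+(W\cap E^{\le i})$ depends only on $(x,\eta)$. Since
\[
U_i=\big(V+(W\cap E^{\le i})\big)\cap\big(V+(W\cap E^{>i-1})\big),
\]
part (b) follows. \qed

\section{Dimensions and the proof of Proposition \ref{prop:deg}}

\subsection{Partial dimensions}
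For almost every fixed $p$, the function $\log\big(\eta^i(B(e))/\eta^i(B(1))\big)$ is $Q_x$-integrable. This follows from \eqref{eq:double}, by comparing products of balls in the spaces $E^j$ with balls in $\R^d$. The ergodic theorem for $\sS_t$ then gives numbers $\gamma_i=\gamma_i(p,\eta)\geq0$ such that
\begin{equation}\label{eq:gamma}
\log\eta^i(B(e^t))=\gamma_it+o(|t|)\qquad\text{as }t\to\pm\infty .
\end{equation}

\begin{lemma}\label{lem:drift}
Almost surely $\dim(V\cap E^i)\le\gamma_i\le\dim(W\cap E^i)$. Moreover,
\[
\int\sum_i\lambda_i\gamma_i\,dP\le-h_F .
\]
\end{lemma}

\begin{proof}
The lower bound on $\gamma_i$ holds because $\eta^i$ is invariant under translations in $V\cap E^i$. The growth rate at infinity does not change under translation. So by \eqref{eq:gamma} and Proposition \ref{prop:Q}(b), $\eta^i$ has local dimension $\gamma_i$ at $\eta^i$-almost every point. This gives the upper bound.

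Put $c(p,\eta)=\log\eta(\chi)-\log\eta(\chi\circ A(p))$. For a measure $\rho$ on $M$ write $\rho[x,t]=\int\chi(e^td(x,y))\,d\rho(y)$. By \eqref{eq:cover}, $\log\mu[\cdot,t]$ is $\mu$-integrable. Stationarity gives
\begin{equation}\label{eq:balance}
0=\iint\log\frac{\mu[x,t]}{f_*\mu[fx,t]}\,d\mu\,d\nu+\iint\log\frac{f_*\mu[fx,t]}{\mu[fx,t]}\,d\mu\,d\nu .
\end{equation}
The first integrand is bounded in absolute value by
\[
\log\frac{\mu(B(x,2\Lip(f)e^{-t}))}{\mu(B(x,e^{-t}/\Lip(f)))} ,
\]
which is uniformly integrable by \eqref{eq:cover} and $(\ast_1)$. As in Section \ref{sec:Q}, its difference from $c(p,\mu_{x,t})$ tends to zero in probability. Hence $c\in L^1(P)$, and the average of the first integral over $[0,T_j]$ tends to $\int c\,dP$.

The second integrand tends a.e.\ to $\log J_f(fx)$. Its negative part is uniformly integrable, by \eqref{eq:cover} with $\rho=f_*\mu$ and $\rho'=\mu$. Fatou's lemma and \eqref{eq:balance} now give $\int c\,dP\le-h_F$.

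The $n$th Birkhoff sum of $c$ under $\tilde F$ is $\log\eta(\chi)-\log\eta(\chi\circ A^n(p))$. For any $\eps>0$ and large $n$, the preimages of $B(1)$ and $B(2)$ under $A^n(p)$ lie between the two products of balls in the $E^i$ with radii $e^{-n(\lambda_i\pm\eps)}$. By the product structure and \eqref{eq:gamma}, the Birkhoff averages tend to $\sum\lambda_i\gamma_i$. So $\int c\,dP=\int\sum\lambda_i\gamma_i\,dP$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:deg}(a)}
Let $\hat\R^d=\{(v,L)\in\R^d\times\R\mathbb P^{d-1}:v\in L\}$ be the blow-up of the origin. The group $\GL(d,\R)$ acts on it, and its projection to $\R^d$ is proper. Since $\mu$ has no atoms, $\mu_{x,t}$ has a unique lift to $\hat\R^d$. Along a subsequence of $T_j$ these lifts give limit laws $\hat Q_x$, which project to $Q_x$.

The maps $g_t$ of Section \ref{sec:Q} satisfy $\|g_t(v)-D_xf\,v\|=o(1)\|v\|$ uniformly on bounded sets. They therefore converge locally uniformly on $\hat\R^d$ as well, and the argument of that section gives $(D_xf)_*\hat Q_x=\hat Q_{fx}$.

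On the invariant set $\{\eta=\delta_0\}$, the lift is a probability measure on $\{0\}\times\R\mathbb P^{d-1}$. Let $\theta_x$ be its mean under $\hat Q_x$ conditioned on this set. Then $\theta$ is an invariant generalized subbundle of rank one. \qed

\subsection{Proof of Proposition \ref{prop:deg}(b)}
By Lemma \ref{lem:drift}, $\gamma_i=0$ whenever $\lambda_i\le0$. The inequality in that lemma then forces $h_F=0$ and $\gamma_i=0$ for all $i$. Thus $\mu$ is invariant. Also $\eta=\delta_0$ a.s., because each nonnegative increment $\log\big(\eta^i(B(e^{t+1}))/\eta^i(B(e^t))\big)$ has the same mean as $\gamma_i$.

For large $t$, the difference $\log\mu[x,t]-\log\mu[x,t+1]$ is a continuous function of $\mu_{x,t}$ that vanishes at $\delta_0$. It is uniformly integrable by \eqref{eq:cover}. Averaging over $t$ gives $\int\log\mu[x,T_j]\,d\mu=o(T_j)$. So the lower local dimension of $\mu$ is zero a.e., and
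\begin{equation}\label{eq:div}
\int d(x,y)^{-\eps}\,d\mu(y)=\infty\qquad\text{for all $\eps>0$ and $\mu$-a.e.\ }x.
\end{equation}

We now use slowly varying weights on pairs of points, in the manner of Patterson \cite{Pa}. Fix $\eps>0$ and let $G(t)=(1+e^{-\eps t})^{-1}$. Both $\log G$ and $\log G'$ are $\eps$-Lipschitz. Since $\mu$ has no atoms, for $0<q<1$ there is a unique $t_x(q)\in\R$ such that
\[
\int G(u_{x,q}(y))\,d\mu(y)=q,\qquad\text{where }u_{x,q}(y)=t_x(q)-\log d(x,y).
\]
Let $\rho_{x,q}$ be the probability measure proportional to $G'(u_{x,q})\mu$, and let $\bar\rho_{x,q}=q^{-1}G(u_{x,q})\mu$. Differentiation in $q$ shows that
\begin{equation}\label{eq:avg}
\bar\rho_{x,q}=\frac1q\int_0^q\rho_{x,q'}\,dq' .
\end{equation}
The measure $\bar\rho_{x,q}$ is proportional to $(e^{\eps t_x(q)}+d(x,\cdot)^\eps)^{-1}\mu$. By \eqref{eq:div}, it tends to $\delta_x$ as $q\to0$, for a.e.\ $x$.

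Let $f$ be a $C^1$ diffeomorphism preserving $\mu$. Put
\[
a=\log\Lip(f),\qquad \varphi(x,y)=\log\frac{d(fx,fy)}{d(x,y)},\qquad\tau(x)=t_{fx}(q)-t_x(q).
\]
Then $|\varphi|\le a$. Invariance of $\mu$ gives
\[
\int G(u_{x,q}+\tau(x)-\varphi(x,\cdot))\,d\mu=\int G(u_{x,q})\,d\mu .
\]
As $G$ is strictly increasing, $|\tau|\le a$. This has two consequences.

First, $f\times f$ preserves the measure $\mu(dx)\bar\rho_{x,q}(dy)$ up to a density in $[e^{-2a\eps},e^{2a\eps}]$.

Second, the bound $|G(u+w)-G(u)-wG'(u)|\le|w|(e^{\eps|w|}-1)G'(u)$ yields
\[
\Big|\tau(x)-\int\varphi(x,y)\,d\rho_{x,q}(y)\Big|\le2a(e^{2a\eps}-1).
\]
The function $\tau$ is a bounded coboundary for $(f,\mu)$, so its integral is zero. By \eqref{eq:avg},
\[
\Big|\iint\varphi(x,y)\,d\bar\rho_{x,q}(y)\,d\mu(x)\Big|\le2a(e^{2a\eps}-1).
\]

Push $\mu(dx)\bar\rho_{x,q}(dy)$ to the projective tangent bundle by $(x,y)\mapsto(x,\R\exp_x^{-1}y)$, choosing the line arbitrarily when $y$ is far from $x$. Take a limit point as $q\to0$, and then a limit point $\Theta$ as $\eps\to0$. These choices do not involve $f$.

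The measure $\Theta$ projects to $\mu$. Since the pairs concentrate near the diagonal, the two consequences show that $\Theta$ is $Df$-invariant and that $\int\log\|Df|_L\|\,d\Theta=0$, for every $f$ preserving $\mu$. The conditional measures of $\Theta$ form an invariant generalized subbundle of rank one. If it were contained in $E^u$, the ergodic theorem would make the $\nu$-mean of this integral positive. \qed

\section{Proof of Proposition \ref{prop:ent}}

By the Margulis--Ruelle inequality, it suffices to bound $h$ from below. Write $s=1+\alpha$.

\subsection{Lyapunov charts}
Let $\eps>0$ be small compared with $1$, with the positive exponents, and with the gaps between exponents. We use the standard Lyapunov charts; see \cite[Chapter 5]{BP} and \cite[Section VI.3]{LQ}. Their construction applies because $(\ast_s)$ makes the $C^s$ norms tempered along orbits. It gives measurable norms $|v|_p=\max_i|v^i|_p$ on $T_xM$ and a measurable function $\ell\ge\max\{1,1/r_0\}$ such that:
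\begin{enumerate}
\item[(i)] $\ell(F^{\pm1}p)\le e^\eps\ell(p)$ and $\|v\|\le|v|_p\le\ell(p)\|v\|$;
\item[(ii)] $e^{\lambda_i-\eps}|v|_p\le|A(p)v|_{Fp}\le e^{\lambda_i+\eps}|v|_p$ for $v\in E^i(p)$;
\item[(iii)] $\tilde f_p=\exp_{f_0x}^{-1}\circ f_0\circ\exp_x$ is defined on $\{|v|_p\le\ell(p)^{-1}\}$, and there $|D_v\tilde f_p-A(p)|\le\eps(\ell(p)|v|_p)^\alpha$ in the corresponding operator norm.
\end{enumerate}
Define the Bowen sets
\[
\mathcal B_n(p)=\{y: d(f^j_\omega y,f^j_\omega x)\le\ell(F^jp)^{-2}\text{ for }0\le j\le n\}.
\]
If $\lambda_i>0$ and $w$ is the difference of two points of $\exp_x^{-1}\mathcal B_n(p)$, then
\begin{equation}\label{eq:cone}
|w^{\le i}|_p\le\max\{|w^{>i}|_p,\ 2e^{-n(\lambda_i-3\eps)}\}.
\end{equation}
Indeed, by (ii) and (iii), a difference in the cone $|w^{>i}|\le|w^{\le i}|$ stays in this cone. It grows at each step by at least $e^{\lambda_i-\eps}-\eps\ge e^{\lambda_i-3\eps}$, and after $n$ steps its norm is at most $2$.

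\subsection{Partitions}
Let $K\subset X$ be a set of positive measure on which $\ell\le\ell_0$. Following Ma\~n\'e \cite{Ma}, let $\tau$ be the first return time to $K$. Put $N=0$ off $K$, and on $K$ put
\[
N(p)=\Big\lceil2\log\ell_0+\sum_{0\le j<\tau(p)}(2\eps+\log\Lip(f_j))\Big\rceil .
\]
By Kac's formula $N$ is integrable. So the discrete variable $\xi(p)=(N(p),\D_{N(p)}(x))$ has finite entropy. Let $\xi_n=(\xi,\xi\circ F,\dots,\xi\circ F^n)$ and
\[
\mathcal C_n(p)=\{y: f^j_\omega y\in\D_{N(F^jp)}(f^j_\omega x)\text{ for }0\le j\le n\}.
\]
This set contains $x$ and is determined by $\omega^+$ and $\xi_n(p)$. By the choice of $N$, we have $\mathcal C_n(p)\subset\mathcal B_n(p)$ for $p\in K$.

We will condition on $\omega^+$ alone, so that the conditional law of $x$ is $\mu$. Write $m(\xi_n(p)\mid\cdot)$ for the conditional probability that $\xi_n$ takes the value $\xi_n(p)$.

\begin{lemma}\label{lem:smb}
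There is $h_\xi\le h$ such that $\limsup\frac1nH(\xi_n\mid\omega^+)\le h_\xi$ and $-\frac1n\log m(\xi_n(p)\mid\omega^+)\to h_\xi$ in probability.
\end{lemma}

\begin{proof}
The relative Shannon--McMillan theorem \cite{Bo} states that $-\frac1n\log m(\xi_n(p)\mid\omega)$ converges in $L^1$ to the relative entropy $h_\xi\le h$ of $\xi$. For any $b\ge1$,
\[
H(\xi_{bn-1}\mid\omega^+)\le\sum_{j=0}^{n-1}H\big(\xi_{b-1}\mid(f_k)_{k\ge-jb}\big),
\]
and the summands decrease to $H(\xi_{b-1}\mid\omega)$. Letting $n\to\infty$ and then $b\to\infty$ gives the first assertion.

The ratio $m(\xi_n(p)\mid\omega^+)/m(\xi_n(p)\mid\omega)$ has mean at most $1$. So for every $\delta>0$, with probability tending to one, $-\frac1n\log m(\xi_n(p)\mid\omega^+)\ge h_\xi-\delta$. These variables are nonnegative, so the bound on their means gives convergence in probability.
\end{proof}

\subsection{Thin sets}
Let $E\subset\R^d$ be a nonzero subspace and let $0<\delta\le1$. Call $S\subset B(1)$ \emph{$(E,\delta,b)$-thin} if its $\delta$-neighborhood meets every translate of $E$ in a set of $(\dim E)$-dimensional volume at most $b$. Define
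\[
\psi_\delta(E,\eta)=\sup_{g,w}\frac{|\eta(g)-\eta(g(\cdot+w))|}{\eta(\chi(\cdot/3))},
\]
where $w\in E\cap B(1)$ and $g\colon\R^d\to[0,1]$ is $\delta^{-1}$-Lipschitz with support in $B(2)$. By the Arzel\`a--Ascoli theorem, $\psi_\delta$ is continuous. It is at most $1$, and it vanishes if $E\subset V(\eta)$. For every $\eta\in\M$ and every $(E,\delta,b)$-thin set $S$,
\begin{equation}\label{eq:thin}
\eta(S)\le(Cb+\psi_\delta(E,\eta))\,\eta(B(6)).
\end{equation}
To see this, take $g=\max\{0,1-\delta^{-1}d(\cdot,S)\}$. The average of $g(\cdot+w)$ over $w\in E\cap B(1)$ is at most $Cb\,1_{B(3)}$.

\subsection{Proof of part (a)}
Choose $K$ with $m(K)>1-\eps$, and fix a large $k$. Let $\lambda_i>0$ and put $u_i=\dim E^{\le i}$. Since the hypothesis holds for every tangent distribution, \eqref{eq:conv} gives
\begin{equation}\label{eq:small}
\int_0^T\!\!\int\psi_{e^{-k}}(E^{\le i}(p),\mu_{x,t})\,dm\,dt=o(T)\qquad(T\to\infty).
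\end{equation}

Put $I_n(t)=I(\xi_n;\D_{t+k}(x)\mid\D_t(x),\omega^+)$. Apply the chain rule along each progression $t+k\N$ and average over $t\in[0,k)$. This gives
\begin{equation}\label{eq:chain}
H(\xi_n\mid\omega^+)\ge\frac1k\int_0^\infty I_n(t)\,dt .
\end{equation}
The number $I_n(t)$ is the mean relative entropy between two conditional laws of $\D_{t+k}(x)$. The law given $(\D_t(x),\omega^+)$ is induced by $\mu(\cdot\mid\D_t(x))$. The law given also $\xi_n$ is carried by atoms meeting $\mathcal C_n(p)$. If $\rho$ is carried by a set $S$, then $D(\rho\|\rho')\ge-\log\rho'(S)$. Therefore
\begin{equation}\label{eq:KL}
I_n(t)\ge\int\log^+\frac{\mu(\D_t(x))}{\mu(R_t(p))}\,dm,
\end{equation}
where $R_t(p)=\{y\in B(x,e^{-t}):d(y,\mathcal C_n(p))\le e^{-t-k}\}$.

Suppose that $p\in K$, that $t$ exceeds a constant depending on $M$, and that $t+k\le n(\lambda_i-3\eps)$. By \eqref{eq:cone}, the $e^{-k}$-neighborhood of $e^t\exp_x^{-1}R_t(p)$ meets each translate of $E^{\le i}$ in a set of diameter at most $C\ell_0e^{-k}$. So $e^t\exp_x^{-1}R_t(p)$ is $(E^{\le i},e^{-k},(C\ell_0e^{-k})^{u_i})$-thin.

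By \eqref{eq:cover}, $\mu(B(x,6e^{-t}))\le C\eps^{-1}\mu(\D_t(x))$ outside a set of measure $\eps$. If this inequality holds and $\psi_{e^{-k}}(E^{\le i},\mu_{x,t})\le e^{-kd}$, then by \eqref{eq:thin} the integrand in \eqref{eq:KL} is at least $ku_i-C'$. Here $C'$ depends only on $M$, $\ell_0$ and $\eps$. Thus, for these $t$,
\[
I_n(t)\ge(ku_i-C')\Big(1-2\eps-e^{kd}\int\psi_{e^{-k}}(E^{\le i},\mu_{x,t})\,dm\Big).
\]

Let $\lambda_i'=\max\{\lambda_i-3\eps,0\}$ and $\lambda_{r+1}'=0$. Use the last bound on the interval $n\lambda'_{i+1}\le t\le n\lambda_i'-k$. By \eqref{eq:small}, \eqref{eq:chain} and Lemma \ref{lem:smb}, letting $n\to\infty$ gives
\[
h\ge(1-2\eps)\sum_{\lambda_i>0}(u_i-C'/k)(\lambda'_i-\lambda'_{i+1}).
\]
Let $k\to\infty$ and then $\eps\to0$. The right side tends to $\sum_{\lambda_i>0}d_i\lambda_i$. \qed

\subsection{Proof of part (b)}
Here $E^u=E^1$ is a line depending only on $x$. Write $\lambda=\lambda_1$ and suppose that $h<\lambda$. We show that $P(E^u\subset V)=0$ for every tangent distribution.

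Choose $\eps$ with $h+5\eps<\lambda$, and let $\beta>0$ be small. Take $K$ compact with $m(K)>1-\beta$, such that $\ell\le\ell_0$ on $K$ and $E^u$ is continuous on the projection of $K$ to $M$. Constants written $C_K$ may depend on these choices, but not on the parameters $k$, $n$, $t$ below.

Let $k$ be large and put $\delta=e^{-k(\lambda-3\eps)}$. By Lemma \ref{lem:smb}, there is a compact $K'\subset K$ with $m(K')>1-2\beta$ on which, for each fixed future, $\xi_k$ takes at most $e^{k(h+\eps)}$ values. Let $G(\omega^+)\subset M$ be the set of $M$-coordinates of the points of $K'$ with future $\omega^+$. Put $G_n(\omega^+)=(f^n_\omega)^{-1}G(\sigma^n\omega^+)$. Then $\int\mu(G_n)\,d\nu^\N>1-2\beta$.

Call $n$ \emph{good} for $p$ if $p\in K$, $F^np\in K$, and
\[
\mu(G_n(\omega^+)\cap B(x,\varrho))\ge\tfrac12\mu(B(x,\varrho))\qquad\text{for all }0<\varrho\le r_0 .
\]
By the Besicovitch maximal inequality, each $n$ is good outside a set of $m$-measure at most $C\beta$.

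Let $e^{t_n(p)}$ be the operator norm of $A^n(p)$ for the Lyapunov norms. It is attained on the line $E^u$. So $t_n$ is an additive cocycle, with increments in $[\lambda-\eps,\lambda+\eps]$.

\begin{claim}\label{cl:thin}
There is $R>0$, independent of $k$, with the following property. If $n$ is good for $p$ and $t_n\le t-R<t_{n+1}$, then
\[
S=e^t\exp_x^{-1}\big(G_n(\omega^+)\cap B(x,e^{-t})\big)
\]
is $(E^u(x),\delta,C_Ke^{-k\eps})$-thin.
\end{claim}

\begin{proof}
Let $c>0$ be small, depending on $K$, and set $R=\log(2\ell_0/c)$. Write $\tilde f^j=\tilde f_{F^{j-1}p}\circ\dots\circ\tilde f_p$. For $|v|_p\le ce^{-t_n}$ and $j\le n$, we claim that
\begin{equation}\label{eq:dist}
|D_v\tilde f^j-A^j(p)|\le C''(c\ell_0)^\alpha e^{t_j},
\end{equation}
where $C''$ depends only on $\lambda$ and $\alpha$. Suppose that this holds for all $j<j_0$. For these $j$ we get $|\tilde f^jv|\le2ce^{t_j-t_n}$. Since $F^np\in K$,
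\[
\ell(F^jp)\,|\tilde f^jv|\le2c\ell_0e^{-(n-j)(\lambda-2\eps)} .
\]
So the orbit stays in the charts, and the errors in (iii) have sum $O((c\ell_0)^\alpha)$. Expanding the product of the derivatives, and using $|A(F^jp)|=e^{t_{j+1}-t_j}\ge1$, proves \eqref{eq:dist} for $j_0$.

For $v\in B(2)$ we have $|e^{-t}v|_p\le ce^{-t_n}$. Hence $\Psi(v)=f^n_\omega(\exp_xe^{-t}v)$ maps $B(2)$ into $B(f^n_\omega x,2c)$. Consider the points of $K'$ with future $\sigma^n\omega^+$ that lie over $\Psi(S)$. Choose one such point $p'=(\omega',x')$ for each value of $\xi_k$ that occurs. The sets $\mathcal C_k(p')\subset\mathcal B_k(p')$ cover $\Psi(S)$, and there are at most $e^{k(h+\eps)}$ of them.

Fix one $p'$ and let $\Psi'=\exp_{x'}^{-1}\circ\Psi$. The points $x'$ and $f^n_\omega x$ lie in the projection of $K$ and are $2c$-close, so their unstable lines are close. Also $t-t_n$ is bounded. If $c$ is small enough, \eqref{eq:dist} therefore shows that $\Psi'$ is $C_K$-Lipschitz on $B(2)$, and that for $v-v'\in E^u(x)$ the vector $w=\Psi'v-\Psi'v'$ satisfies
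\[
|w^{>1}|_{p'}\le\tfrac12|w^1|_{p'},\qquad \|v-v'\|\le C_K|w^1|_{p'} .
\]
Suppose also that $v$ and $v'$ are within $\delta$ of $S\cap\Psi^{-1}\mathcal B_k(p')$. Then \eqref{eq:cone} gives $|w^1|_{p'}\le|w^{>1}|_{p'}+C_K\delta$, whence $\|v-v'\|\le C_K\delta$.

Summing over $p'$, the $\delta$-neighborhood of $S$ meets each line parallel to $E^u(x)$ in length at most $C_K\delta e^{k(h+\eps)}\le C_Ke^{-k\eps}$.
\end{proof}

Choose $p$ with law $m$ and $t$ uniform in $[0,T]$. For $t\geq R$, define $n$ by $t_n\le t-R<t_{n+1}$. Only indices $n\le T/(\lambda-\eps)$ occur, each on an interval of length at most $\lambda+\eps$. So $n$ is defined and good with probability at least $1-C\beta-o(1)$ as $T\to\infty$. By \eqref{eq:double}, $\mu_{x,t}(B(1))\ge\beta\mu_{x,t}(B(6))$ with probability at least $1-C\beta$.

When both events occur, $\mu_{x,t}(S)\ge\frac\beta2\mu_{x,t}(B(6))$. Claim \ref{cl:thin} and \eqref{eq:thin} then give
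\[
\psi_\delta(E^u(x),\mu_{x,t})\ge\beta/2-C_Ke^{-k\eps}\ge\beta/4,
\]
provided $k$ was chosen large enough. Apply \eqref{eq:conv} to $\min\{1,4\psi_\delta/\beta\}$, which vanishes when $E^u\subset V$. We obtain $P(E^u\subset V)\le C\beta$. Since $C$ does not depend on $\beta$, this probability is zero, contrary to the hypothesis. \qed

\section{Proofs of remaining theorems}

\subsection{Proof of Theorem \ref{thm:ac}}
Alberti and Marchese associate to each finite Borel measure $\rho$ on $\R^d$ a Borel field of subspaces $T_\rho(x)$, its \emph{decomposability bundle}. We use three published facts.
\begin{enumerate}
\item Let $\rho=\int\rho_\tau\,d\tau$ be an integral of a measurable family of measures. Suppose that each $\rho_\tau$ is absolutely continuous with respect to $k$-dimensional Hausdorff measure on a $k$-rectifiable set $N_\tau$. Then $T_xN_\tau\subset T_\rho(x)$ for a.e.\ $\tau$ and $\rho_\tau$-a.e.\ $x$ \cite[Proposition 2.9]{AM}.
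\item Every Lipschitz function is differentiable along $T_\rho(x)$ at $\rho$-a.e.\ $x$ \cite[Theorem 1.1]{AM}.
\item If every Lipschitz function on $\R^d$ is differentiable $\rho$-a.e., then $\rho$ is absolutely continuous \cite[Theorem 1.14]{DR}.
\end{enumerate}

Let $\mu$ be SRB. Disintegrate $m$ along a measurable partition subordinate to the fiber-wise unstable manifolds, and project to $M$. This writes $\mu$ as an integral of absolutely continuous measures on unstable manifolds. Work in a coordinate chart of $M$. By (1), $E^u(\omega,x)\subset T_\mu(x)$ for $m$-a.e.\ $(\omega,x)$, so $V^u(x)\subset T_\mu(x)$.

By Lemma \ref{lem:sub}(b), $V^u$ is an invariant subbundle containing $E^u$. Under the hypothesis of (a) it is all of $TM$. Then (2) and (3) show that $\mu$ is absolutely continuous in each chart. This proves (a).

Under the hypotheses of (b), alternative (1) of Theorem \ref{thm:main} is excluded. So $\mu$ is finitely supported or SRB, and in the second case (a) applies. \qed

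\subsection{Proof of Corollary \ref{cor:surface}}
Here $\lambda_1$ is simple. An invariant subbundle that does not contain $E^u=E^1$ is a line field. By Lemma \ref{lem:sub}(a) and ergodicity it equals $E^2$, which is then non-random. So if (1) and (2) fail, $\mu$ is SRB by Theorem \ref{thm:main}. If $E^u$ is not non-random, no proper invariant subbundle contains it, and Theorem \ref{thm:ac}(a) applies. \qed

\subsection{Proof of Theorem \ref{thm:stiff}}
Suppose that $\mu$ is not invariant, so that $h_F>0$. For a subspace $L$ that splits along the $E^i$, put
\[
\Lambda(L)=\sum_i\lambda_i\dim(L\cap E^i).
\]
This function takes finitely many values. By Lemma \ref{lem:sub}(a), on any invariant generalized subbundle it is an invariant function of $(x,L)$.

Take a tangent distribution and set $U=V+\sum_{\lambda_i<0}U_i$. By Proposition \ref{prop:main}, $U$ is an equivariant function of $(x,\eta)$. Its intersection with $E^i$ is $W\cap E^i$ if $\lambda_i<0$, and $V\cap E^i$ otherwise. Lemma \ref{lem:drift} gives
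\[
\int\Lambda(U)\,dP\le\int\sum_i\lambda_i\gamma_i\,dP\le-h_F<0 .
\]
Conditioning as in Section \ref{sec:gen}, we obtain an invariant generalized subbundle on which $\Lambda$ is a negative constant.

It remains to find an actual subbundle, which we do by the usual Harder--Narasimhan argument. Among invariant generalized subbundles with constant $\Lambda$, consider those with the least value $\Lambda_0<0$. Let $\theta$ be one of these with maximal rank. Given $x$, choose $L$ and $L'$ independently with law $\theta_x$.

The laws of $L+L'$ and $L\cap L'$ are equivariant. By conditioning and minimality, $\Lambda\ge\Lambda_0$ on both almost surely; this includes the zero subspace, where $\Lambda=0$. Since $L$ and $L'$ split along the $E^i$,
\[
\Lambda(L+L')+\Lambda(L\cap L')=\Lambda(L)+\Lambda(L')=2\Lambda_0 .
\]
So $\Lambda(L+L')=\Lambda_0$, and maximality of the rank forces $L=L'$ almost surely. Hence $\theta_x$ is a Dirac measure. It defines an invariant subbundle whose exponents have sum $\Lambda_0<0$. \qed

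\end{document}
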